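\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}
\makeatletter
\def\subsubsection{\@startsection{subsubsection}{3}%
  \normalparindent{.5\linespacing\@plus.7\linespacing}{-.5em}%
  {\normalfont\bfseries}}
\makeatother

\newcommand{\kk}{\mathbf{k}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\pf}{\par\medskip\noindent{\sl Proof.} }
\newcommand{\epf}{\hfill$\Box$\par}

\begin{document}
\title{The bounded Burnside problem for graded algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theorems of Levitzki, Kostrikin and Zelmanov deduce local nilpotence from a uniform bound on the nil index of all the elements of an algebra. We ask whether, in a positively graded algebra, a bound on the homogeneous elements is enough. For associative algebras we prove that it is, over any field. For Lie algebras we prove that it is not, over any field of positive characteristic $p$. If $p\geq5$, there is a finitely generated graded restricted Lie algebra of exponential growth in which $x^{[p]}=0$ for all homogeneous $x$. There are also finite $p$-groups with a fixed number of generators and arbitrarily large class in which all the sections $\gamma_k/\gamma_{pk+1}$ have exponent dividing $p$.
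\end{abstract}

\maketitle

\section*{Introduction}

Let $A$ be a finitely generated algebra over a field. If $A$ is associative and satisfies $x^n=0$, it is nilpotent, as Levitzki showed in 1946 \cite{Lev}. If $A$ is a Lie algebra and satisfies the Engel identity $(\ad x)^n=0$, it is nilpotent as well. This is due to Kostrikin in characteristic zero and in characteristic $p\geq n$ \cite{Kos}, and to Zelmanov in general \cite{Zel90,Zel17}. These results on Lie algebras lie behind the solution of the restricted Burnside problem. Golod's examples \cite{Gol} show that the uniform bound $n$ is needed.

The algebras that arise from groups are graded, and the orders of the elements of the group give direct information only on their \emph{homogeneous} elements. One is thus led to the \emph{bounded Burnside problem for graded algebras}: is a finitely generated, positively graded algebra nilpotent as soon as its homogeneous elements are nilpotent, or ad-nilpotent in the Lie case, of bounded index?

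The answer is known to be positive in the presence of a polynomial identity. This follows from the theorem of Kaplansky, Levitzki and Shirshov in the associative case, and from Zelmanov's theorem in the Lie case; see \cite{Zel17} for both. For associative algebras of characteristic zero with an identity, Chanyshev \cite{Cha} proved nilpotence for gradings by any semigroup, assuming only that finitely many homogeneous components generate. In the other direction, when the index is not bounded, an associative algebra with nilpotent homogeneous elements need not even be nil \cite{Smo}.

This article treats the problem without any polynomial identity. We first bound from below the growth of an algebra given by generators and relations, and from above the proportion of primitive elements in a graded Hopf algebra. This proportion is at most about $1/k$ in degree $k$. Killing the powers of the homogeneous primitive elements therefore costs few relations, provided that they are counted in the quotient and not in the free algebra.

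We then show that the answer is negative for Lie algebras over every field of characteristic $p>0$. For each power $q\geq5$ of $p$, the restricted Lie algebra on $42$ generators of degree one, subject to $x^q=0$ for all homogeneous $x$, has exponential growth. Two generators suffice if $q\geq16$ (theorem \ref{T-Lie}). The same estimates produce infinite, finitely generated, residually finite $p$-groups whose dimension subgroups satisfy $D_k^q\subset D_{qk+1}$ for all $k$ (theorem \ref{T-group}).

The closest earlier examples are the self-similar nil Lie algebras \cite{PSZ,Bar} and the algebras of maximal class \cite{CMN}, which have polynomial growth. Over a finite field the hypothesis involves only finitely many elements in each degree, and such narrow algebras may well satisfy it for some index. We claim no novelty for existence in that weak form. To our knowledge, the statement over arbitrary fields, with index $p$ itself for $p\geq5$, is new, and so are the groups.

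We finally turn to associative algebras, where the answer is positive over every field (corollary \ref{C-assoc}). The problem for Lie algebras of characteristic zero is not settled here.

\section{Filtered algebras and normal words}

The estimate proved in this section belongs to the family of inequalities of Golod and Shafarevich \cite{GS} and, for inhomogeneous relations, of Vinberg \cite{Vin}.

\subsection{Presentations}

\subsubsection{Notation}\label{S-notation}
Let $\kk$ be a field and $X$ a totally ordered alphabet with $d$ letters. We write $F=\kk\langle\langle X\rangle\rangle$ for the algebra of noncommutative power series and $\fm$ for its augmentation ideal. The {\sl initial form} of a nonzero series is its nonzero homogeneous component of lowest degree, and this degree is the {\sl order} of the series.

Let $R$ be a set of nonzero series of order at least $2$, with a finite number $r_j$ of elements of each order $j$. Let $I$ be the ideal of $F$ generated by $R$. The initial forms of the elements of $I$ span an ideal $\gr I$ of $\kk\langle X\rangle$. We set
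$$a_n=\dim\,(\kk\langle X\rangle/\gr I)_n,\qquad b_n=a_0+\dots+a_n=\dim F/(I+\fm^{n+1}),$$
and $b_n=0$ for $n<0$. One has $a_0=1$, $a_1=d$ and
\begin{equation}\label{E-sub}
a_{m+n}\leq a_ma_n.
\end{equation}

\subsubsection{Normal words}
The {\sl leading word} of a nonzero series is the lexicographically smallest word occurring in its initial form. The leading word of a product is the product of the leading words. A word is {\sl normal} if it is not the leading word of an element of $I$. Factors of normal words are normal, and there are exactly $a_n$ normal words of length $n$.

\subsection{A lower bound for products}

\subsubsection{Proposition}\label{P-glue}
{\it For all $m,n\geq1$,
$$a_{m+n}\geq a_ma_n-\sum_{j\geq2}r_j\sum_{i=1}^m a_{m-i}\,b_{n-\max(1,j-i)}.$$}

\pf We work in $\bar F=F/\fm^{m+n+1}$ and denote by $\bar I$ the image of $I$. Let $U$ be the span of the normal words of length less than $m$, and $W$ the span of those of length $m$. Let $T$ be the set of non-normal words of length at most $m$ whose proper prefixes are all normal. For $v\in T$, choose $f_v\in I$ with leading word $v$, and put $J=\sum_{v\in T}f_v\bar F\subset\bar I$.

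Each word has exactly one of the following forms, in a unique way: a normal word $u$ of length less than $m$; a product $wy$ with $w$ normal of length $m$; a product $vy$ with $v\in T$. By triangularity, the corresponding elements $u$, $wy$, $f_vy$ of order at most $m+n$ form a basis of $\bar F$. Hence
$$\bar F=U\oplus W\bar F\oplus J,$$
and the three projections preserve the powers of $\fm$.

An element of $U\oplus W\bar F$ of order at most $m$ has a normal leading word, so it does not lie in $\bar I$. It follows that $\bar I=M\oplus J$, where $M=W\bar F\cap\bar I$, and that the nonzero elements of $M$ have order at least $m+1$. In particular $\bar F/\bar I\cong U\oplus W\bar F/M$, so that
$$\dim W\bar F/M=a_m+\dots+a_{m+n}.$$

Both $M$ and $J$ are right ideals, so the projection $\rho:\bar I\to M$ is a morphism of right modules. Applying it to $\bar I=(U+W\bar F+J)R\bar F$ gives
$$M=W\bar I+\sum_{u,r}\rho(ur)\bar F,$$
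where $r$ runs over $R$ and $u$ over the normal words of length less than $m$.

The quotient $W\bar F/W\bar I$ is isomorphic to $W\otimes F/(I+\fm^{n+1})$ and has dimension $a_mb_n$. Suppose that $u$ has length $m-i$ and that $r$ has order $j$, and put $s=\max(1,j-i)$. Then $\rho(ur)$ lies in $W\fm^s$. Its class modulo $W\bar I$ is annihilated by $I+\fm^{n-s+1}$, and thus generates a submodule of dimension at most $b_{n-s}$. Therefore
$$a_m+\dots+a_{m+n}\geq a_mb_n-\sum_jr_j\sum_{i=1}^ma_{m-i}\,b_{n-\max(1,j-i)}.$$
By (\ref{E-sub}) one has $a_m+\dots+a_{m+n-1}\leq a_mb_{n-1}$, and the proposition follows.
\epf

\section{Primitive elements}

From here to the end of section \ref{S-groups}, the field $\kk$ has characteristic $p>0$. Our references are Jacobson \cite[Chapter V]{Jac} for restricted Lie algebras and Reutenauer \cite{Reu} for Lyndon words.

\subsection{Restricted Lie algebras}

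\subsubsection{The free case}\label{S-free}
Make $\kk\langle X\rangle$ a Hopf algebra by declaring the letters primitive. Its primitive elements form the free restricted Lie algebra $\ff$ on $X$. We write $x^p$ for the $p$-map of a restricted Lie algebra, and $x^{p^s}$ for its iterates.

A {\sl Lyndon word} is a nonempty word that is strictly smaller than each of its nontrivial rotations. Every word has a unique factorization $w_1^{e_1}\cdots w_t^{e_t}$ with Lyndon words $w_1>\dots>w_t$ and exponents $e_i\geq1$. Here a proper prefix of a word is smaller than the word. The standard bracketing $P_w$ of a Lyndon word $w$ is a Lie polynomial with leading word $w$. The elements $P_w^{p^s}$, $s\geq0$, form a basis of $\ff$, and their leading words $w^{p^s}$ are distinct.

\subsubsection{Definition}
The ideal $I$ is {\sl of Lie type} if $\gr I$ is generated by a graded restricted ideal $\fj$ of $\ff$. In that case $\kk\langle X\rangle/\gr I$ is the restricted enveloping algebra $u(\fg)$ of $\fg=\ff/\fj$. It is a Hopf algebra whose space of primitive elements is $\fg$. We set $g_k=\dim\fg_k$, so that $g_k\leq a_k$.

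\subsection{The proportion of primitive elements}

The description of normal words in the next proof is classical. It goes back to Shirshov; see Lalonde and Ram \cite{LR} for ordinary enveloping algebras, and Kharchenko \cite{Kha} for a general form.

\subsubsection{Proposition}\label{P-prim}
{\it If $I$ is of Lie type, then for all $k\geq1$
$$g_k\leq\frac{a_k}{k}+a_{k/p},$$
where $a_{k/p}=0$ if $p$ does not divide $k$.}

\pf The leading word of a nonzero homogeneous element of $\ff$ has the form $w^{p^s}$, with $w$ Lyndon. Let $\mathcal N$ be the set of words of this form that are not leading words of elements of $\fj$. The corresponding elements $P_w^{p^s}$ project to a basis of $\fg$. Order this basis so that $w$ is non-increasing.

By the restricted Poincar\'e--Birkhoff--Witt theorem, the ordered monomials in this basis with exponents less than $p$ form a basis of $u(\fg)$. Call their leading words, computed in $\kk\langle X\rangle$, {\sl admissible}. Thus a word with Lyndon factorization $w_1^{e_1}\cdots w_t^{e_t}$ is admissible if and only if $w_i^{p^s}\in\mathcal N$ whenever the coefficient of $p^s$ in the base $p$ expansion of $e_i$ is nonzero. By uniqueness of the factorization, there are $a_n$ admissible words of length $n$. A word that is not admissible has a factor $w^{p^s}\notin\mathcal N$, so it is not normal. Since there are also $a_n$ normal words of length $n$, the admissible words are exactly the normal ones.

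Let $w\in\mathcal N$ be a Lyndon word of length $k$, and let $w'$ be obtained by deleting its last letter. Then $w$ and $w'$ are normal. The first Lyndon factor of $w'$, if there is one, is a proper prefix of $w$ and is smaller than $w$. So the Lyndon factorization of $ww'$ consists of $w$, with exponent one, followed by that of $w'$. Hence $ww'$ is admissible. Its factors of length $k$ are the $k$ distinct rotations of $w$, which are therefore normal. Distinct Lyndon words have no rotation in common, so $\mathcal N$ contains at most $a_k/k$ Lyndon words of length $k$.

Any other word of length $k$ in $\mathcal N$ is normal and is the $p$-th power of its prefix of length $k/p$. There are at most $a_{k/p}$ such words.
\epf

\section{The Lie case}

\subsection{A growth criterion}

We now combine the two propositions in an induction that proves $a_n$ to be supermultiplicative up to a constant. Bounds of this shape are known for languages with few forbidden words, see Pavlov \cite{Pav} and Bui and Rosenfeld \cite{BR}. In our situation the relations are not monomial, and their number depends on the unknown quotient.

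\subsubsection{Constants}\label{S-const}
Let $q$ be a power of $p$. We assume that one of the following cases holds, and define $\lambda$ and $\beta=\lambda/(\lambda-1)$ accordingly:
$$\begin{array}{lllll}
\text{(A)}& q\geq5,& d=42,& \lambda=36,& \beta=36/35;\\
\text{(B)}& q\geq16,& d=2,& \lambda=17/9,& \beta=17/8.
\end{array}$$
Put $\theta=(q+1)/(q+2)$. Then $\theta d\geq\lambda$ and $\theta^{-q-1}<\mathrm e=2.718\ldots$ We fix an integer $j_0\geq5$ such that
\begin{equation}\label{E-j0}
\frac{\beta}{\theta^2}\sum_{j\geq j_0}(j+\beta-2)\lambda^{-j}\leq\frac{0.07}{q+2}.
\end{equation}

\subsubsection{Lemma}\label{L-num}
{\it Let $a_k$ and $g_k$, for $1\leq k\leq k_0$, be integers with $0\leq g_k\leq a_k$ and $a_1=d$. Assume that for $k\geq2$
$$a_k\geq\max(4,\lambda^k),\qquad \frac{g_k}{a_k}\leq\frac1k+\lambda^{-k/2}.$$
Put $\tau_k=(qk+\beta-2)\binom{g_k+q-1}{q}a_k^{-q}$. Then $\mathrm e\beta(q+2)\sum_k\tau_k<0.93$.}

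\pf The terms with $g_k=0$ vanish, and we discard them. Regard $q\geq5$ as an integer variable, the other data being fixed. Replacing $q$ by $q+1$ multiplies $(q+2)\tau_k$ by
$$\frac{q+3}{q+2}\cdot\frac{(q+1)k+\beta-2}{qk+\beta-2}\cdot\frac{g_k+q}{(q+1)a_k}\leq\frac87\cdot\frac54\cdot\Bigl(\frac16+\frac12\Bigr)<1.$$
It is thus enough to take $q=5$ in case (A) and $q=16$ in case (B).

In case (A), $\tau_1\leq(4+\frac1{35})\binom{46}{5}42^{-5}<0.0424$. For $k\geq2$ one has
$$\frac{g_k+4}{a_k}\leq\frac1k+6^{-k}+4\cdot36^{-k}\leq\frac{1.07}{k},$$
whence $\tau_k\leq 5k(1.07/k)^5/120$ and
$$\sum_{k\geq2}\tau_k\leq\frac{1.07^5}{24}(\zeta(4)-1)<0.0049.$$
As $7\mathrm e\beta<19.6$ and $19.6\times0.0473<0.93$, this case is proved.

In case (B), $\tau_1\leq(16+\frac18)\cdot17\cdot2^{-16}<0.0042$. For $k\geq2$ write
$$\binom{g_k+15}{16}a_k^{-16}=\prod_{i=1}^{16}\frac{g_k+i-1}{ia_k}.$$
Each factor is at most $g_k/a_k$, which is at most $3/k$ because $k\lambda^{-k/2}\leq2$. Since $g_k\leq a_k$ and $a_k\geq4$, the $i$-th factor is also at most $(i+3)/(4i)$, which is at most $2/5$ for $i\geq5$. Hence $\tau_k\leq17k(3/k)^4(2/5)^{12}$ and
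$$\sum_{k\geq2}\tau_k\leq1377\,(2/5)^{12}(\zeta(3)-1)<0.0047.$$
Finally, $18\mathrm e\beta<104$ and $104\times0.0089<0.93$.
\epf

\subsubsection{Proposition}\label{P-growth}
{\it Assume that $I$ is of Lie type and that $R$ is the union of two sets:
\begin{itemize}
\item a set whose elements have orders divisible by $q$, with at most $\binom{g_k+q-1}{q}$ elements of order $qk$ for each $k\geq1$;
\item a set whose elements have pairwise distinct orders, all at least $j_0$.
\end{itemize}
Then $a_{m+n}\geq\theta a_ma_n$ for all $m,n\geq0$. In particular $a_n\geq(\theta d)^n$ for all $n$.}

\pf We argue by induction on $m+n$, and may assume $m,n\geq1$. The induction hypothesis gives $a_s\geq\lambda a_{s-1}$ for $1\leq s<m+n$. For these $s$, and for $s=0$, one has therefore
$$a_s\geq\lambda^s,\qquad b_s\leq\beta a_s.$$

Consider a nonzero term $a_{m-i}b_{n-s}$ in proposition \ref{P-glue}, where $s=\max(1,j-i)$. Then $s\leq n$ and $j\leq m+n$. By induction $a_m\geq\theta a_{m-i}a_i$ and $a_n\geq\theta a_{n-s}a_s$, so that
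\begin{equation}\label{E-term}
a_{m-i}b_{n-s}\leq\frac{\beta}{\theta^2}\cdot\frac{a_ma_n}{a_ia_s}.
\end{equation}
Let $\sigma_j$ be the sum of the numbers $1/(a_ia_s)$ over the indices $i$ giving nonzero terms. We bound it in two ways.

First, $a_ia_s\geq\lambda^j$ if $i<j$, and $a_ia_s\geq\lambda^{i+1}$ if $i\geq j$. As $\sum_{t\geq1}\lambda^{-t}=\beta-1$, we get
\begin{equation}\label{E-sigma1}
\sigma_j\leq(j+\beta-2)\lambda^{-j}.
\end{equation}

Next, let $j=qk$. If $i<j$, write $i=tk+c$ with $0\leq c<k$. Then $j-i=(q-t-1)k+(k-c)$, and the induction hypothesis gives
$$a_i\geq\theta^ta_k^ta_c,\qquad a_{j-i}\geq\theta^{q-t-1}a_k^{q-t-1}a_{k-c}.$$
By (\ref{E-sub}) it follows that $a_ia_{j-i}\geq\theta^{q-1}a_k^q$. If $i\geq j$, the same computation for the pair $(j-1,1)$ gives
$$a_ia_1\geq\lambda^{i-j+1}a_{j-1}a_1\geq\lambda^{i-j+1}\theta^{q-1}a_k^q.$$
Summing over $i$,
\begin{equation}\label{E-sigma2}
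\sigma_{qk}\leq(qk+\beta-2)\,\theta^{1-q}a_k^{-q}.
\end{equation}

Only the indices $k\leq(m+n)/q$ occur, and they satisfy the hypotheses of lemma \ref{L-num}. Indeed $a_2=d^2\geq4$, because all the relations have order at least $5$. Moreover $a_{k/p}\leq\lambda^{-k/2}a_k$, so the bound on $g_k/a_k$ follows from proposition \ref{P-prim}.

We now insert (\ref{E-term}) in proposition \ref{P-glue}, using (\ref{E-sigma2}) for the first set of relations and (\ref{E-sigma1}), (\ref{E-j0}) for the second. This yields
$$\frac{a_{m+n}}{a_ma_n}\geq1-\frac{\beta}{\theta^{q+1}}\sum_k\tau_k-\frac{0.07}{q+2}\geq1-\frac{0.93}{q+2}-\frac{0.07}{q+2}=\theta,$$
which completes the induction.
\epf

\subsection{Lie algebras with a homogeneous Engel condition}

\subsubsection{Theorem}\label{T-Lie}
{\it Let $\kk$ be any field of characteristic $p>0$ and let $q$ be a power of $p$. Assume that $q\geq5$ and $d=42$, or that $q\geq16$ and $d=2$. Let $\fg$ be the graded restricted Lie algebra with $d$ generators of degree one and relations $x^q=0$ for all homogeneous $x$. Then, for all $n$,
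$$\dim u(\fg)_n\geq\Bigl(\frac{q+1}{q+2}\,d\Bigr)^n.$$
The ordinary Lie subalgebra $L$ generated by $\fg_1$ satisfies $(\ad x)^q=0$ for all homogeneous $x$, and $\limsup_k(\dim L_k)^{1/k}>1$. In particular $L$ is not nilpotent.}

\pf Write $\fg=\ff/\fj$. For each $k$, choose a complement $V_k$ of $\fj_k$ in $\ff_k$, and let $R_k$ be the span of the elements $v^q$, $v\in V_k$. The power $v^q$ is a homogeneous polynomial of degree $q$ in the $g_k$ coordinates of $v$, with coefficients in $\kk\langle X\rangle$. Hence
\begin{equation}\label{E-Rk}
\dim R_k\leq\binom{g_k+q-1}{q}.
\end{equation}

Let $R$ be the union of bases of the $R_k$. These relations are homogeneous, so $\gr I$ is the ideal of $\kk\langle X\rangle$ generated by $R\subset\fj$. We claim that $\fj_n\subset\gr I$, by induction on $n$. If $qk\leq n$ and $x\in\ff_k$, write $x=v+y$ with $v\in V_k$ and $y\in\fj_k$. By induction $y\in\gr I$, so $x^q\equiv v^q\equiv0$ modulo $\gr I$. Thus the restricted ideal $\ff\cap\gr I$ contains all the generators of $\fj$ of degree at most $n$, and the claim follows.

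Therefore $I$ is of Lie type, with associated Lie algebra $\fg$, and proposition \ref{P-growth} gives the bound on $u(\fg)$. For homogeneous $x$ one has $(\ad x)^q=\ad(x^q)=0$.

By \ref{S-free}, $u(\fg)$ is generated by $L$, so it is a quotient of the ordinary enveloping algebra of $L$. The latter has Hilbert series $\prod_k(1-t^k)^{-\dim L_k}$. If $\limsup_k(\dim L_k)^{1/k}$ were at most $1$, this product would converge for $0<t<1$, contrary to the bound just proved.
\epf

\subsubsection{Remark}
For $p\geq5$ one may take $q=p$. For $p=3$ and $p=2$ the smallest values allowed are $9$ and $8$. If $q=2$, the relations of degree two already make $\fg$ abelian and finite-dimensional. The cases $q=3,4$ are not covered by our estimates. By Zelmanov's theorem \cite{Zel17}, the algebra $L$ satisfies no polynomial identity.

\section{Groups with sections of bounded exponent}\label{S-groups}

In this section $\kk=\Fp$.

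\subsection{Dimension subgroups}
For a group $G$, let $\Delta$ be the augmentation ideal of $\Fp[G]$, and let $D_k(G)$ be the subgroup of elements $g$ with $g-1\in\Delta^k$. We use the following results of Jennings, Lazard and Quillen; see \cite[Chapters 11 and 12]{DDMS} and \cite{Qui}.

One has $D_k(G)=\prod_{ip^s\geq k}\gamma_i(G)^{p^s}$, where $\gamma_i(G)$ is the lower central series. Commutators and $p$-th powers make $\fg(G)=\bigoplus_kD_k(G)/D_{k+1}(G)$ a restricted Lie algebra, and there is a natural isomorphism
$$u(\fg(G))\cong\bigoplus_{n\geq0}\Delta^n/\Delta^{n+1}.$$
The free group $\Phi$ of rank $d$ embeds in $F$ as the group generated by the elements $1+x$, $x\in X$. This embedding identifies $\Fp[\Phi]/\Delta^n$ with $F/\fm^n$, and $\fg(\Phi)$ with $\ff$.

Consequently, if $G$ is the quotient of $\Phi$ by relators $h\in D_2(\Phi)$, the ideal $I$ generated by the series $h-1$ is of Lie type, and its Lie algebra is $\fg(G)$. We call the order of the series $h-1$ the {\sl depth} of $h$.

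\subsection{Theorem}\label{T-group}
{\it Let $q$ and $d$ be as in theorem \ref{T-Lie}. There is an infinite, residually finite $p$-group $G$ with $d$ generators such that, for all $k\geq1$,
$$g\in D_k(G)\ \Longrightarrow\ g^q\in D_{qk+1}(G).$$}

\pf We impose two families of relators on $\Phi$. To obtain a torsion group we proceed as Golod does \cite{Gol}. Enumerate the nontrivial elements $w_1,w_2,\ldots$ of $\Phi$. Taking a $p$-th power multiplies the depth by $p$. We can thus choose relators $w_i^{p^{e_i}}$ whose depths are distinct and at least $j_0$.

The other relators are chosen by induction on $k$, those of step $k$ having depth $qk$. Relators of depth greater than $k$ do not affect the quotient by $D_{k+1}$. Hence the degree $k$ component $\fg_k$ of the Lie algebra of the final group is already known, as a quotient of $\ff_k$, before step $k$. Choose a subspace $V_k\subset\ff_k$ mapping isomorphically onto $\fg_k$. As in (\ref{E-Rk}), there are nonzero elements $v_1,\dots,v_r\in V_k$, with $r\leq\binom{g_k+q-1}{q}$, such that every $v^q$, $v\in V_k$, is a linear combination of the $v_i^q$. Lift $v_i$ to $h_i\in D_k(\Phi)$ and impose the relators $h_i^q$. The series $h_i^q-1=(h_i-1)^q$ has initial form $v_i^q$, so these relators have depth $qk$.

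Let $G_0$ be the resulting group. By proposition \ref{P-growth}, $\fg(G_0)$ is infinite-dimensional. The elements $v_i^q$ vanish in $\fg(G_0)$, so $x^q=0$ for all $x\in\fg(G_0)_k$. This is the implication in the statement, for $G_0$. The group $G=G_0/\bigcap_kD_k(G_0)$ has the same quotients by its dimension subgroups. These quotients are finite, and $G$ has all the required properties.
\epf

\subsection{Corollary}
{\it Let $p\geq5$. There are finite $p$-groups $P$ with $42$ generators and arbitrarily large class such that $\gamma_k(P)/\gamma_{pk+1}(P)$ has exponent dividing $p$ for every $k\geq1$. If $p\geq17$, two generators suffice.}

\pf Take $q=p$ and $P=G/D_{c+1}(G)$. The $p$-th powers of homogeneous elements vanish in $\fg(G)$, so by \ref{S-free} it is generated in degree one as an ordinary Lie algebra. Being infinite-dimensional, it is nonzero in every degree. It follows that $D_k(P)=\gamma_k(P)D_{k+1}(P)$, hence $D_k(P)=\gamma_k(P)$ by descending induction, and $P$ has class $c$.
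\epf

\section{The associative case}

In this section the field is arbitrary, and $A=\bigoplus_{m\geq1}A_m$ is a graded associative algebra without unit. Until corollary \ref{C-assoc} we assume that $A$ is generated by a finite set $X$ of homogeneous elements of any degrees, that every word in $X$ is nilpotent in $A$, and that $A$ is not nilpotent.

\subsection{An infinite nonzero word}

A quotient of $A$ is nilpotent if and only if the finitely many words of some length vanish in it. By Zorn's lemma there is a graded ideal that is maximal among those with a non-nilpotent quotient. Let $B$ be this quotient. Every nonzero graded ideal of $B$ contains a power $B^\ell$. We call a word {\sl nonzero} if its value in $B$ is nonzero.

Recall that a two-sided infinite word is {\sl uniformly recurrent} if each of its finite factors occurs in it with bounded gaps. The words $z$ in the next lemma play the part of the markers of symbolic dynamics.

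\subsubsection{Lemma}\label{L-marker}
{\it There is a uniformly recurrent two-sided infinite word $\omega$ over $X$, all of whose finite factors are nonzero, with the following property. For each $C\geq0$ there are a factor $z$ of $\omega$ and an integer $N\geq1$ such that $zB_ez=0$ for $N\leq e\leq N+C$.}

\pf We construct finite sets of words $\Sigma_0=X,\Sigma_1,\ldots$ such that the semigroups $\Sigma_C^+$ they generate decrease, and such that the span of each $\Sigma_C^+$ in $B$ contains a power of $B$.

Assume that the span of $\Sigma_C^+$ contains $B^\ell$. Choose $N\geq1$ with $B_e\subset B^\ell$ for all $e\geq N$. Choose a finite subset $V$ of $\Sigma_C^+$ whose span contains $B_e$ for $N\leq e\leq N+C$.

Start with any nonzero word $z\in\Sigma_C^+$. For each $v\in V$ in turn, replace $z$ by $z'=(zv)^tz$, where $t\geq0$ is the largest integer for which this word is nonzero. Such an integer exists because $zv$ is nilpotent. Then $z'vz'=(zv)^{2t+1}z=0$. Since $z'$ begins and ends with $z$, the relations obtained for the earlier elements of $V$ are preserved. We end with a nonzero word $z_C\in\Sigma_C^+$ such that $z_CB_ez_C=0$ for $N\leq e\leq N+C$.

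The ideal generated by $z_C$ contains a power of $B$, so $B^\ell z_CB^\ell$ contains some power $B^{\ell'}$. Each word of length between $\ell'$ and $2\ell'-1$ is thus equal in $B$ to a linear combination of words $uz_Cu'$, with $u,u'\in\Sigma_C^+$. Let $\Sigma_{C+1}$ be the finite set of words $uz_Cu'$ used in these combinations. Any word of length at least $\ell'$ is a product of words of length between $\ell'$ and $2\ell'-1$. So the span of $\Sigma_{C+1}^+$ contains $B^{\ell'}$, and the construction continues.

Let $Y_C$ be the set of two-sided infinite words whose finite factors are nonzero and occur in elements of $\Sigma_C^+$. It is closed and shift-invariant. It is nonempty by compactness, since $\Sigma_C^+$ spans an infinite-dimensional space and so contains arbitrarily long nonzero words. The decreasing intersection of the $Y_C$ contains a minimal nonempty closed invariant subset, and any point $\omega$ of this subset is uniformly recurrent. Every long enough factor of an element of $\Sigma_{C+1}^+$ contains $z_C$. Hence $z_C$ is a factor of $\omega$.
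\epf

\subsection{Cutting into blocks of equal degree}

\subsubsection{Progressions}\label{S-glasner}
Write $\omega$ along the real line, starting a letter at $0$ and giving an interval of length $e$ to each letter of degree $e$. Let $E\subset\Z$ be the set of endpoints of these intervals. For $x<y$ in $E$, the factor $\omega[x,y]$ lying between $x$ and $y$ has degree $y-x$. The indicator sequence of $E$ is uniformly recurrent, so its orbit closure under the shift is minimal.

A subset of $\Z^2$ is {\sl syndetic} if every point of $\Z^2$ is within a bounded distance of it, for the maximum norm. We use the following form of van der Waerden's theorem, due to Glasner \cite{Gla}. Let $T$ be a minimal homeomorphism of a compact metric space $Y$, and let $(a,m)\in\Z^2$ act on $Y^{n+1}$ by $T^a\times T^{a+m}\times\dots\times T^{a+nm}$. Then the orbit closure of any diagonal point is minimal.

In a minimal system, the return times of a point to any of its neighbourhoods form a syndetic set. Applied to the indicator sequence of $E$, this shows that for each $n$ the set
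$$S_0=\{(a,m)\in\Z^2\ |\ a,\,a+m,\dots,a+nm\in E\}$$
is syndetic. If all the generators have degree one, then $S_0=\Z^2$ and Glasner's theorem is not needed.

\subsubsection{Theorem}\label{T-blocks}
{\it For each $n\geq1$ there are words $W_1,\dots,W_n$ of the same degree such that, in $B$,
$$W_1\cdots W_n\neq0\qquad\text{and}\qquad W_jW_k=0\ \text{ for all }k\leq j.$$}

\pf Say that a pair $(x,y)$ of points of $E$ is {\sl null within distance $Q$} if $\omega[x',x]\,\omega[y,y']=0$ for some $x',y'\in E$ with $x-Q\leq x'<x$ and $y<y'\leq y+Q$.

Let $S\subset S_0$ be syndetic and let $0\leq i<j\leq n$. We claim that, for some $Q$, the elements $(a,m)\in S$ such that $(a+jm,a+im)$ is null within distance $Q$ form a syndetic set.

Let $H$ be an integer such that every point of $\Z^2$ is within distance $H$ of $S$, and put $C=(n+1)H+n$. By lemma \ref{L-marker}, there are a factor $z$ of $\omega$ and $N\geq1$ with $zB_ez=0$ for $N\leq e\leq N+4C$. Take any $(a_0,m_0)\in\Z^2$. Below, ``bounded'' means bounded independently of this point.

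By uniform recurrence, an occurrence of $z$ ends at a point $x_0$ at bounded distance from $a_0+jm_0$, and an occurrence of $z$ begins at a point $y_0$ at bounded distance from $a_0+im_0$. Put
$$x_1=x_0+N+C,\quad y_1=y_0-C,\quad m_1=\Bigl\lfloor\frac{x_1-y_1}{j-i}\Bigr\rfloor,\quad a_1=y_1-im_1.$$
Then $(a_1,m_1)$ is at bounded distance from $(a_0,m_0)$. Moreover $a_1+im_1=y_1$ and $|a_1+jm_1-x_1|<n$. Choose $(a,m)\in S$ within distance $H$ of $(a_1,m_1)$. The points $x=a+jm$ and $y=a+im$ lie in $E$ and differ from $x_1$ and $y_1$ by at most $C$. Hence
$$N\leq x-x_0\leq N+2C,\qquad 0\leq y_0-y\leq2C.$$
It follows that
$$\omega[x_0-\deg z,\,x]\ \omega[y,\,y_0+\deg z]=zuz,$$
where $u$ is a word of degree between $N$ and $N+4C$. This product is zero, which proves the claim with $Q=\deg z+N+2C$.

Starting from $S_0$, apply the claim to each pair $i<j$ in turn. We obtain a syndetic set $S\subset S_0$ and an integer $Q$ that serve for all the pairs at once. Choose $(a,m)\in S$ with $m\geq Q$, and put $W_k=\omega[a+(k-1)m,\,a+km]$. The product $W_1\cdots W_n$ is a factor of $\omega$, so it is nonzero. If $k\leq j$, the pair $(a+jm,\,a+(k-1)m)$ is null within distance $m$. Thus a suffix of $W_j$ times a prefix of $W_k$ is zero.
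\epf

\subsubsection{Corollary}\label{C-assoc}
{\it Let $A$ be a positively graded associative algebra over any field, and let $n\geq1$. Then $A$ is locally nilpotent in each of the following cases:
\begin{itemize}
\item[i)] $x^n=0$ for every homogeneous element $x$;
\item[ii)] every homogeneous element is nilpotent and, for each $m$, some nonzero multilinear polynomial of degree $n$ vanishes whenever all its arguments lie in $A_m$.
\end{itemize}}

\pf Every finite subset of $A$ lies in a subalgebra generated by finitely many homogeneous elements, so we may assume that $A$ is such an algebra. Suppose that it is not nilpotent. The hypotheses pass to the quotient $B$. Take $W_1,\dots,W_n$ as in theorem \ref{T-blocks}. A product of $n$ of these words vanishes unless their indices increase strictly.

In case i), this gives $(W_1+\dots+W_n)^n=W_1\cdots W_n\neq0$, a contradiction. In case ii), substitute the $W_k$ in the polynomial attached to their common degree, in such a way that a monomial with nonzero coefficient becomes $W_1\cdots W_n$. All the other monomials vanish, and we get a contradiction again.
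\epf

\subsubsection{Remark}
The corollary does not extend to gradings of rank two. By \cite{CCSS}, there is an infinite word over $\{0,1,3,4\}$ with no three consecutive blocks of the same length and the same sum. Consider the monomial algebra whose nonzero words are the factors of this word, graded by length and sum. It is finitely generated and not nilpotent, although $x^3=0$ for each homogeneous $x$.

\end{document}
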